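\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\operatorname{D}}
\newcommand{\DA}{D_A^{\mathrm{alt}}}
\newcommand{\DB}{D_B^{\mathrm{alt}}}
\newcommand{\Yf}{Y_{\mathrm{free}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\SAT}{\mathsf{SAT}}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}

\title{A Short Proof of Additive Inapproximability of\\
Deterministic Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
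\maketitle

\begin{abstract}
Yao asked in 1979 how hard it is to calculate the deterministic
communication complexity of a Boolean function from its truth table.
Gaspers, He and Mackenzie proved that estimating it within any fixed
additive error is NP-hard, both for unrestricted protocols and for
protocols in which the players alternate after every bit. They use a
separate construction for each model.

We give a short proof of both theorems from a single table. Given a graph
$G$ on $n$ vertices, with $n$ a power of four, we construct in
deterministic polynomial time a total Boolean table whose cost in either
model is within six bits of $60\log n+\log\chi(G)$. The lower bound is a
fooling-set argument and the upper bound is an explicit protocol. The
classical hardness of approximating the chromatic number $\chi(G)$ then
gives every fixed gap.

The same table gives stronger conclusions in both models. On tables with
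$T$ entries, estimation is NP-hard within additive error $a\log T$ for
every fixed $a<1/244$, and within every fixed multiplicative factor below
$61/60$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A Boolean matrix $M$ describes a task for two players. Alice is handed a
row, Bob is handed a column, and they exchange bits until the entry where
the two meet is known. The number of bits that the best deterministic
protocol needs on its worst input is denoted $\D(M)$.

Now give an algorithm all $T$ entries of $M$ and ask it for $\D(M)$. The
complexity of this task was raised by Yao~\cite{Yao79}. Exact computation
was shown NP-hard in 2025 by Hirahara, Ilango and Loff~\cite{HIL25} and,
independently, by Gaspers, He and Mackenzie~\cite{GHM}. The current version
of~\cite{GHM} proves that the problem stays NP-hard under any fixed
additive error. That theorem is the subject of this paper. We prove it by a
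direct reduction from graph coloring, whose construction and analysis
occupy Section~\ref{sec:construction}.

\paragraph{The difficulty of a large gap.}
Hardness for every fixed error needs, for each $k$, tables whose cost is at
most $B$ on satisfiable formulas and at least $B+k$ on the others. The
proof in~\cite{GHM} gains these $k$ bits one at a time. Each round applies
several interlacing operations and must deliver a matrix that stays hard
after inputs are deleted. Keeping the size polynomial then calls for tuple
lists of limited independence and for moment estimates under conditioning.

We obtain the whole gap in one step. The cost of our table is
$\log\chi(G)$ plus a known offset, up to six bits. A constant \emph{factor}
in the chromatic number therefore becomes a constant \emph{number of bits}.

\paragraph{Speaking and output rules.}
In the model defining $\D$, one player may send many bits in a row, and the
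transcript must determine the answer. We write $\DA$ for the cost when the
players must also alternate after every bit, with Alice first. Yao's own
convention, with cost $\Yf$, requires alternation but lets either player
start, and only the receiver of the last bit has to learn the answer.
Alternation is handled in~\cite{GHM} by a second reduction, based on
hypergraph coloring and small-bias arrays. Our upper-bound protocol already
alternates, and our lower bound holds for all protocols, so one reduction
suffices.

\subsection{Results}\label{sec:results}

The table compares the two proofs. An entry ``NP-hard'' refers to
deterministic polynomial-time reductions.

\begin{center}\small
\begin{tabular}{@{}llll@{}}
\toprule
Protocol model & Error & In \cite{GHM} & Here\\
\midrule
Unrestricted & any fixed additive error & NP-hard & NP-hard\\
Alternating & any fixed additive error & NP-hard & NP-hard, same table\\
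Unrestricted & $a\log T/\log\log T$, $a<1/8$ &
  implies subexponential sparse SAT & NP-hard\\
Both & $a\log T$, $a<1/244$ & not covered & NP-hard\\
Both & factor below $61/60$ & not covered & NP-hard\\
\bottomrule
\end{tabular}
\end{center}

Our main statement contains Theorems~1.1 and~1.2 of~\cite{GHM}.

\begin{theorem}[Fixed gaps in both models]\label{thm:fixed}
Fix an integer $k\ge1$. There is a deterministic polynomial-time algorithm
that turns a $3$-CNF formula $\Phi$ into an explicit total Boolean table
$M$ and an integer $B$ satisfying
\[
\Phi\in\SAT\ \Longrightarrow\ \D(M)\le\DA(M)\le B,\qquad
\Phi\notin\SAT\ \Longrightarrow\ \DA(M)\ge\D(M)\ge B+k.
\]
The table is square, and its side length is a power of two.
\end{theorem}

The gap carries over to the other conventions. Let $\DB$ be the analogue of
$\DA$ with Bob first, and call $\D$, $\DA$, $\DB$, $\min\{\DA,\DB\}$ and
$\Yf$ the \emph{five costs}.

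\begin{corollary}[All conventions]\label{cor:yao}
If any of the five costs can be estimated within a fixed additive error in
deterministic polynomial time, then $\mathsf P=\NP$. If this can be done in
bounded-error randomized polynomial time, then $\NP\subseteq\BPP$.
\end{corollary}

Starting from a larger coloring gap, we get errors that grow with the
table.

\begin{theorem}[Growing errors]\label{thm:growing}
Let $C$ be one of the five costs, and fix $0\le a<1/244$ and
$1\le\rho<61/60$. Suppose a polynomial-time algorithm, on all sufficiently
large tables $M$ with $T$ entries,
\begin{enumerate}
\item[(i)] estimates $C(M)$ within additive error $a\log T$, or
\item[(ii)] returns a number between $C(M)$ and $\rho\,C(M)$.
\end{enumerate}
Then $\mathsf P=\NP$ if the algorithm is deterministic, and
$\NP\subseteq\BPP$ if it is bounded-error randomized.
\end{theorem}

Corollaries~1.4 and~1.5 of~\cite{GHM} concern errors of order
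$\log T/\log\log T$ and $\log\log T$. Both follow from part~(i), with
polynomial time in place of their subexponential and quasipolynomial
bounds. All the statements above come from the following reduction, which
applies to every graph after padding.

\begin{theorem}[From colorings to protocols]\label{thm:reduction}
Given a graph $G$ on $n$ vertices, where $n\ge4$ is a power of four, one
can construct in deterministic polynomial time a total Boolean table $M_G$
with $n^{61}$ rows and $n^{61}$ columns such that
\[
60\log n+\log\chi(G)\ \le\ \D(M_G)\ \le\ \DA(M_G)\ \le\
60\log n+2\ceil{\log_4\chi(G)}+4 .
\]
The right side is less than $60\log n+\log\chi(G)+6$.
\end{theorem}

\subsection{Proof dependencies}

Theorem~\ref{thm:reduction} is proved from the definitions.
Theorem~\ref{thm:fixed} uses one outside result, the constant-factor
hardness of chromatic number due to Lund and Yannakakis~\cite{LY94}. This
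is no stronger a starting point than the one in~\cite{GHM}:
Appendix~\ref{app:source} derives it in a few lines from the gap version of
$3$-coloring used there. Theorem~\ref{thm:growing} uses Zuckerman's
hardness result for chromatic number~\cite{Zuc07}. No lemma of~\cite{GHM}
is used.

\section{Technical overview}\label{sec:overview}

\subsection{Filling in a partial table}

Give Alice a vertex $u$ of $G$ and Bob a vertex $v$. Ask them to answer $1$
when $u=v$ and $0$ when $uv$ is an edge, and leave the other entries
unspecified. The players can do this by comparing colors, at a cost of
about $\log\chi(G)$. Conversely, the leaves that a protocol reaches on the
pairs $(v,v)$ properly color $G$.

A total table must commit to the other entries, without knowing a coloring.
Suppose we set them to $1$. Equal colors still settle the answer. When the
colors differ, however, the players must find out whether $uv$ is an edge.
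Exchanging the two names does this for $2\log n$ bits, which swamps the
quantity $\log\chi(G)$ that we want to measure.

\subsection{Paying for the names}

We make the players solve a second problem as well, and output the AND of
the two answers. The second problem depends on $u$, $v$ and further inputs,
and it has three properties for some $m=O(\log n)$.
\begin{enumerate}
\item It has a fooling set of size $4^m$ for each value of $u=v$, so it
needs $2m$ bits there.
\item It can be solved with about $2m$ bits \emph{without learning $u$ or
$v$}.
\item If $u\ne v$ and both names are known, it can be solved with about
$2m-2\log n$ bits.
\end{enumerate}
The players begin by comparing colors. If the colors agree, there is no
edge and they use property~2. If not, they exchange names, and property~3
refunds the cost of doing so. Either branch takes about
$\log\chi(G)+2m$ bits. For the lower bound, we show that each of the $4^m$
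fooling labels yields a proper coloring of $G$ on its own set of leaves.

\subsection{Four points on a cycle}

The second problem consists of $m$ intersection tests on $\Z_4$. In each
test, both players hold a point, and each may have to enlarge it to a set
of at most two points. The vertex $u$ decides where Alice enlarges, and $v$
decides where Bob does. When $u=v$, exactly one player enlarges in every
test, and this gives the fooling set. When both enlarge, two of Alice's
four points become interchangeable, so she can send a trit in place of two
bits. An error-correcting code guarantees enough such tests whenever
$u\ne v$.

\section{Related work}\label{sec:related}

\paragraph{Hardness of communication measures.}
Kushilevitz and Weinreb~\cite{KW09} obtained inapproximability of $\D$ from
cryptographic assumptions. NP-hardness was next proved for partial
matrices by Ilango, Loff and Oliveira~\cite{ILO20}, and for protocols with
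a constant number of rounds by Hirahara, Ilango and Loff~\cite{HIL21}.
Graph coloring is a source problem in both papers. The exact-hardness proof
of~\cite{HIL25} is short and builds on a vertex-cover reduction of Jiang
and Ravikumar~\cite{JR93}, but it does not give additive gaps. The only
earlier proof of Theorem~\ref{thm:fixed} that we know of is that
of~\cite{GHM}.

\paragraph{Borrowed ingredients.}
Reading a coloring from the rectangles that cover a diagonal goes back to
Orlin~\cite{Orl77}. Taking many copies of the diagonal, so that the other
entries contribute little, is the idea behind the inapproximability of
biclique cover~\cite{GH07,CHHK14}. Those reductions concern overlapping
rectangles and do not supply a short deterministic protocol.

One block of our gadget is the $4\times4$ cyclic matrix with rank three and
a fooling set of size four. Dietzfelbinger, Hromkovi\v{c} and
Schnitger~\cite{DHS96} used its tensor powers to separate fooling sets from
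rank. The full gadget is an instance of Yannakakis's clique versus
independent set problem~\cite{Yan91} on the $4$-cycle. Our code is
Gilbert's greedy code~\cite{Gil52}. Interleaving two useful messages so that
alternation wastes no turns is also done in~\cite{GHM}. The step we have not
seen elsewhere is to let codewords choose the gadget's blocks, so that
distinct vertices get a cheaper problem than equal ones.

\paragraph{Reading guide.}
Section~\ref{sec:prelim} fixes conventions and states the coloring results.
Section~\ref{sec:construction} proves Theorem~\ref{thm:reduction}, and
Section~\ref{sec:gaps} deduces the hardness statements.

\section{Preliminaries}\label{sec:prelim}

Logarithms without a subscript are binary, and $[m]=\{1,\dots,m\}$. Graphs
are undirected and have no loops.

\subsection{Protocols}

A protocol is a binary tree. Each inner node belongs to one player, whose
input determines the bit sent there, and each leaf carries an output. The
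cost is the depth of the tree. The input pairs that reach a given leaf form
a rectangle, that is, the product of a set of rows and a set of
columns~\cite{KN97}. In Yao's convention the transcript still determines
when the protocol stops, but the output is computed by the receiver of the
last bit, or by a designated player if nothing is sent. A randomized
estimator must meet its guarantee with probability at least $2/3$.

Each of the five costs $C$ satisfies
\begin{equation}\label{eq:compare}
\D(M)-1\le C(M)\le\DA(M)+1 .
\end{equation}
For the left inequality, let the player who knows the answer announce it.
For the right one, use an optimal Alice-first protocol, preceded by a dummy
bit if Bob has to start.

\subsection{Hardness of coloring}

\begin{theorem}[Lund and Yannakakis~\cite{LY94}; see also~\cite{KLS00}]
\label{thm:LY}
For every constant $h\ge1$ there are an integer $c\ge1$ and a deterministic
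polynomial-time reduction from $3$-SAT to graphs $G$ such that
$\chi(G)\le c$ for satisfiable formulas and $\chi(G)\ge hc$ for
unsatisfiable ones.
\end{theorem}

\begin{theorem}[Zuckerman~\cite{Zuc07}, derandomizing~\cite{FK98}]
\label{thm:Z}
For every constant $0<\varepsilon<1/2$ there is a deterministic
polynomial-time reduction from $3$-SAT to graphs $G$, on $n_0\ge2$
vertices, such that $\chi(G)\le n_0^{\varepsilon}$ for satisfiable formulas
and $\chi(G)\ge n_0^{1-\varepsilon}$ for unsatisfiable ones.
\end{theorem}

To \emph{pad} a graph on $n_0\ge1$ vertices, add isolated vertices until
their total number is the next power of four $n\ge4$. This keeps the
chromatic number, and $n_0\le n\le4n_0$.

\section{The gap construction}\label{sec:construction}

Throughout this section, $G=(V,E)$ has $n=4^\ell$ vertices, with
$\ell\ge1$, and each vertex has a name of $2\ell$ bits. We put $m=60\ell$,
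so that $2m=60\log n$. The only numerical fact we need is $3^5<2^8$.

\subsection{Encoding the graph}

We first give every vertex a set of coordinates.

\begin{lemma}[Separated sets]\label{lem:code}
One can compute, in deterministic time polynomial in $n$, sets
$S_v\subseteq[m]$ for $v\in V$ such that $|S_u\setminus S_v|\ge10\ell$
whenever $u\ne v$.
\end{lemma}

\begin{proof}
Choose words $w_v\in\{0,1\}^{30\ell}$ one at a time, each at Hamming
distance at least $10\ell$ from all earlier ones. A chosen word rules out
\[
\sum_{j<10\ell}\binom{30\ell}{j}
\le2^{10\ell}\sum_{j=0}^{30\ell}\binom{30\ell}{j}2^{-j}
=\frac{3^{30\ell}}{2^{20\ell}}<2^{28\ell}
\]
words. There are only $2^{2\ell}$ vertices, so a word is always available,
and we find it by trying all $2^{30\ell}=n^{15}$ candidates. Let $S_v$ be
the support of $w_v$ followed by its bitwise complement. Every position at
which $w_u$ and $w_v$ differ contributes one element to $S_u\setminus S_v$.
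\end{proof}

Next we define two ways to enlarge a point of $\Z_4=\{0,1,2,3\}$:
\[
P(0)=\{0,2\},\quad P(1)=\{1,3\},\quad P(2)=\{2\},\quad P(3)=\{3\},
\qquad Q(b)=\{b,b+1\}.
\]
The following facts can be read from these definitions.
\begin{enumerate}
\item[(F1)] Both $a\in P(b)$ and $b\in P(a)$ hold if and only if $a=b$.
The same is true for $Q$.
\item[(F2)] All elements of $P(a)$ have the parity of $a$, while $Q(b)$ has
exactly one element of each parity.
\item[(F3)] Each of $P(0)$ and $P(1)$ meets every $Q(b)$.
\end{enumerate}
Figure~\ref{fig:gadget} shows the resulting intersection tests.

\begin{figure}[ht]
\[
\begin{array}{c|cccc|cccc}
 &\{0\}&\{1\}&\{2\}&\{3\}&Q(0)&Q(1)&Q(2)&Q(3)\\ \hline
\{0\}&1&0&0&0&1&0&0&1\\
\{1\}&0&1&0&0&1&1&0&0\\
\{2\}&0&0&1&0&0&1&1&0\\
\{3\}&0&0&0&1&0&0&1&1\\ \hline
P(0)&1&0&1&0&1&1&1&1\\
P(1)&0&1&0&1&1&1&1&1\\
P(2)&0&0&1&0&0&1&1&0\\
P(3)&0&0&0&1&0&0&1&1
\end{array}
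\]
\caption{An entry is $1$ when the two sets meet. If exactly one player
enlarges, the diagonal of the block is a fooling set. If both enlarge, the
block has only three distinct rows.}
\label{fig:gadget}
\end{figure}

\begin{definition}[The table]\label{def:table}
Both the rows and the columns of $M_G$ are indexed by $V\times\Z_4^m$. For
each $i\in[m]$, a row $(u,x)$ and a column $(v,y)$ determine the sets
\[
A_i=\begin{cases}P(x_i),&i\in S_u,\\ \{x_i\},&i\notin S_u,\end{cases}
\qquad\qquad
B_i=\begin{cases}\{y_i\},&i\in S_v,\\ Q(y_i),&i\notin S_v.\end{cases}
\]
The entry $M_G((u,x),(v,y))$ is $1$ if and only if $uv\notin E$ and
$A_i\cap B_i\ne\emptyset$ for every $i\in[m]$.
\end{definition}

\subsection{A protocol gives many colorings}

\begin{proposition}\label{prop:lower}
Every cover of the ones of $M_G$ by all-one rectangles has at least
$4^m\chi(G)$ members. Hence $\D(M_G)\ge2m+\log\chi(G)$.
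\end{proposition}

\begin{proof}
Each diagonal entry $M_G((v,x),(v,x))$ is $1$, because $G$ has no loops and
$x_i\in A_i\cap B_i$ for all $i$. Let $R(v,x)$ be a member of the cover
containing this entry. We claim that
\begin{equation}\label{eq:fool}
R(u,x)=R(v,y)\quad\Longrightarrow\quad uv\notin E\ \text{ and }\ x=y .
\end{equation}
Indeed, the common rectangle contains the two crossed entries, so
\[
M_G((u,x),(v,y))=1\qquad\text{and}\qquad M_G((v,y),(u,x))=1 .
\]
The first equation gives $uv\notin E$. Now fix $i\in[m]$.
\begin{itemize}
\item If $i\in S_v\setminus S_u$, the first equation says that $\{x_i\}$
meets $\{y_i\}$. If $i\in S_u\setminus S_v$, the second one says so.
\item If $i$ lies in both sets, the equations give $y_i\in P(x_i)$ and
$x_i\in P(y_i)$.
\item If $i$ lies in neither, they give $x_i\in Q(y_i)$ and
$y_i\in Q(x_i)$.
\end{itemize}
By (F1), $x_i=y_i$ in every case, which proves~\eqref{eq:fool}.

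Thus, for each fixed $x$, the map $v\mapsto R(v,x)$ is a proper coloring of
$G$ and uses at least $\chi(G)$ rectangles. Different values of $x$ share
no rectangle, so there are at least $4^m\chi(G)$ in total. Finally, the
leaves with output $1$ of a protocol of depth $d$ give a cover with at most
$2^d$ members.
\end{proof}

\subsection{A coloring gives an alternating protocol}

\begin{proposition}\label{prop:upper}
If $\chi(G)\le4^q$ for an integer $q\ge0$, then $\DA(M_G)\le2m+2q+4$.
\end{proposition}

\begin{proof}
A \emph{round} is one bit from Alice followed by one bit from Bob. Fix a
proper coloring whose colors are strings of $2q$ bits. Alice holds $(u,x)$
and Bob holds $(v,y)$.

\smallskip\noindent\emph{Comparing colors ($q+1$ rounds).}
Alice sends the first half of the color of $u$ while Bob sends the second
half of the color of $v$. In one further round, each player reports whether
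the half received matches the same half of his or her own color. The
transcript now shows whether the colors are equal.

In either case, the next $m$ rounds leave each player with a private check,
and the entry is $1$ exactly when both checks succeed.

\smallskip\noindent\emph{Equal colors ($m$ rounds).}
Here $uv\notin E$. In round $i$, Alice sends the parity of $x_i$. Let $z_i$
be the unique element of $Q(y_i)$ with that parity. Bob's reply says which
of the two elements of $\Z_4$ with that parity is $z_i$. Since
$A_i\subseteq P(x_i)$ and $B_i\subseteq Q(y_i)$, fact (F2) gives
$A_i\cap B_i\subseteq\{z_i\}$. Alice checks that $z_i\in A_i$ for all $i$,
and Bob checks that $z_i\in B_i$ for all $i$.

\smallskip\noindent\emph{Different colors ($m$ rounds).}
Here $u\ne v$. The players exchange the names of $u$ and $v$ in $2\ell$
rounds. By Lemma~\ref{lem:code}, they can then agree, through a fixed rule,
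on a partition $[m]=J\sqcup I_A\sqcup I_B$ with
\[
J\subseteq S_u\setminus S_v,\qquad
|J|=10\ell,\qquad|I_A|=21\ell,\qquad|I_B|=29\ell .
\]
For $i\in J$ we have $A_i=P(x_i)$ and $B_i=Q(y_i)$. By (F3), replacing
$x_i=0$ by $x_i=1$ does not change whether these sets meet. After this
replacement, the tuple $(x_i)_{i\in J}$ takes at most
$3^{10\ell}<2^{16\ell}$ values. The players interleave two messages:
\[
\begin{array}{lll}
\text{Alice:}&(x_i)_{i\in J}\text{ and }(x_i)_{i\in I_A}
  &16\ell+42\ell=58\ell\text{ bits},\\
\text{Bob:}&(y_i)_{i\in I_B}&58\ell\text{ bits}.
\end{array}
\]
Together with the names, this takes $2\ell+58\ell=m$ rounds. Bob checks
that $uv\notin E$ and that $A_i\cap B_i\ne\emptyset$ for all
$i\in J\cup I_A$. Alice checks that $A_i\cap B_i\ne\emptyset$ for all
$i\in I_B$.

\smallskip\noindent\emph{Answer (one round).}
Each player announces the result of his or her check, and the output is the
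AND of these two bits. The protocol has $q+m+2$ rounds in all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
The side length of $M_G$ is $n\,4^m=n^{61}$, and Lemma~\ref{lem:code} and
Definition~\ref{def:table} compute its entries in polynomial time. Every
alternating protocol is also an unrestricted one, so $\D\le\DA$. The outer
bounds are Proposition~\ref{prop:lower} and Proposition~\ref{prop:upper}
with $q=\ceil{\log_4\chi(G)}$. For this value, $2q<\log\chi(G)+2$.
\end{proof}

\section{Deterministic gap tables}\label{sec:gaps}

\subsection{Fixed errors}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Apply Theorem~\ref{thm:LY} with $h=2^{k+6}$, and pad the resulting graph
$G$ to $n$ vertices. Output $M=M_G$ and
\[
B=60\log n+2\ceil{\log_4c}+4<60\log n+\log c+6 .
\]
If $\Phi$ is satisfiable, then $\chi(G)\le c$, and
Theorem~\ref{thm:reduction} gives $\DA(M)\le B$. Otherwise
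$\chi(G)\ge2^{k+6}c$, and it gives
$\D(M)\ge60\log n+\log c+k+6>B+k$. The side length $n^{61}$ is a power of
two.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:yao}]
For additive error $a$, apply Theorem~\ref{thm:fixed} with an integer
$k>2a+2$. By~\eqref{eq:compare}, the cost is at most $B+1$ for a
satisfiable formula and at least $B+k-1$ otherwise. An accurate estimate is
therefore below $B+k/2$ exactly when the formula is satisfiable.
\end{proof}

\subsection{Growing errors}

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
Fix a rational $0<\varepsilon<1/2$ with $244a<1-2\varepsilon$ and
$\rho(60+\varepsilon)<61-\varepsilon$. Apply Theorem~\ref{thm:Z} and pad the
graph $G$ to $n$ vertices, so that $n/4\le n_0\le n$. By
Theorem~\ref{thm:reduction} and~\eqref{eq:compare},
\begin{align*}
\Phi\in\SAT&\ \Longrightarrow\ C(M_G)\le L:=(60+\varepsilon)\log n+7,\\
\Phi\notin\SAT&\ \Longrightarrow\ C(M_G)\ge U:=(61-\varepsilon)\log n-3 .
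\end{align*}
The table has $\log T=122\log n$. Once $n$ exceeds a constant, we therefore
have $U-L>2a\log T$ and $\rho L<U$, and the estimator's guarantee applies.
Comparing the estimate with $(L+U)/2$ in case~(i), or with $U$ in
case~(ii), decides $\Phi$. For smaller $n$, compute $\chi(G)$ by exhaustive
search.
\end{proof}

\section{Remaining approximation questions}\label{sec:conclusion}

We did not optimize the constant $61/60$. It is close to one because the
offset $60\log n$ is much larger than the largest possible value of
$\log\chi(G)$. Is $\D$ NP-hard to approximate within every constant factor?

The reduction also applies to the binary rank, the least number of all-one
rectangles that partition the ones of a table. By
Propositions~\ref{prop:lower} and~\ref{prop:upper}, the binary rank of
$M_G$ lies between $4^m\chi(G)$ and $64\cdot4^m\chi(G)$. With
Theorem~\ref{thm:Z}, it is therefore NP-hard to approximate within
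$T^{\delta}$ for every fixed $\delta<1/122$. A nearly linear factor in the
side length was claimed in~\cite{CHHK14}, but Parnas~\cite{Par26} reports
that its authors later found a flaw in that part of their paper. What is
the right exponent?

\appendix
\section{Coloring promises from SAT}\label{app:source}

We derive Theorem~\ref{thm:LY} by a standard graph-product argument from
the promise on which the unrestricted construction of~\cite{GHM} rests.
That promise follows from the PCP theorem~\cite{Din07} and the reduction of
Bogdanov, Obata and Trevisan~\cite[Theorem~14]{BOT02}, and reads as
follows. There are constants $\Delta\ge1$ and $0<\gamma\le1$ and a
deterministic polynomial-time reduction from $3$-SAT to nonempty graphs
$F$, with all degrees between $1$ and $\Delta$, such that $F$ is
$3$-colorable if the formula is satisfiable. If it is not, every assignment
of three colors leaves at least a $\gamma$ fraction of the edges of $F$
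monochromatic.

\begin{proof}[Proof of Theorem~\ref{thm:LY}]
Let $F$ have $N$ vertices, and hence at least $N/2$ edges. Put
$\delta=\gamma/(2\Delta)$. Define a graph $H$ on $V(F)\times\Z_3$ by
joining $(u,a)$ to $(v,b)$ when $u=v$ and $a\ne b$, or when $uv\in E(F)$
and $a=b$. Choose a constant $r\ge1$ with $(1-\delta)^{-r}\ge h$, and put
$c=3^r$. The output graph $G$ has vertex set $V(H)^r$, and two tuples are
adjacent when they are adjacent in $H$ in at least one coordinate.

If $f:V(F)\to\Z_3$ properly colors $F$, then $(v,a)\mapsto f(v)+a$ properly
colors $H$. Coloring each coordinate in this way gives $\chi(G)\le c$.

Now let the formula be unsatisfiable. An independent set of $H$ is a proper
partial $3$-coloring of $F$. Extend it arbitrarily. Each of the at least
$\gamma N/2$ monochromatic edges meets a vertex that was uncolored, so at
least $\delta N$ vertices were uncolored. Thus independent sets of $H$ have
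size at most $(1-\delta)N$. An independent set of $G$ projects to an
independent set of $H$ in every coordinate, so it has size at most
$((1-\delta)N)^r$. Therefore
$\chi(G)\ge(3N)^r/((1-\delta)N)^r\ge hc$.
\end{proof}

\section*{AI methodology}

The construction, the proofs and the text were produced by Claude, an AI
model made by Anthropic. Unlike the proofs of~\cite{GHM}, they have not
been formalized in a proof assistant.

\end{document}
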